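\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\d}{\,\mathrm d}

\begin{document}
\title[Harnack inequality for the singular PME]{On the Harnack inequality for the singular porous medium equation below the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded nonnegative local solutions to the singular porous medium equation obey a Harnack inequality that is uniform up to the extinction time if and only if $m>\frac{n-2}{n+2}$. In this range we deduce the optimal interior regularity for the equation and for its obstacle problem.
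\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with nonnegative solutions to the porous medium equation (PME)
\begin{equation}\label{pme}
\partial_tu-\Delta u^m=0
\end{equation}
in $n\ge2$ space dimensions, in the singular range $0<m<1$. General references are \cite{DGV,V1,V2}. Two exponents play a role, the critical exponent and the smaller Sobolev exponent,
\[
m_c=\frac{n-2}{n},\qquad m_s=\frac{n-2}{n+2}.
\]

In a connected domain, each time slice of a supersolution is either positive or identically zero \cite{MSch}. Moring and Scheven \cite{MS} used this alternative to identify weak solutions to the obstacle problem with minimal supersolutions. The alternative is qualitative. Its quantitative form for solutions would be a Harnack inequality whose constant does not deteriorate as the solution approaches zero. Such an inequality governs the regularity at the zero set, where the equation is singular.

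For $m>m_c$ the matter is classical. The intrinsic Harnack inequality holds in forward, backward and elliptic form \cite{DK,DGV}, and solutions are analytic in space and Lipschitz in time \cite{DKV}. For $m\le m_c$ that inequality is false, and much of the local theory is open, as is pointed out in \cite{MSch}. The substitutes in \cite{BV} and \cite[Chapter 6]{DGV} have constants that depend on a quotient of integral norms of the solution, which is not controlled near an extinction time. Bernstein's method gives gradient estimates for $m>1-\frac4{n+3}$, see \cite{Xu}; for $n=3$ this threshold is again $m_c$. See also \cite{SY} for recent estimates of Hamilton type on manifolds. The whole range $m>m_s$ has been reached for the Cauchy--Dirichlet problem with zero boundary values \cite{BH,DKV}. There the proofs use global energy estimates that have no counterpart for local solutions.

Our main objective is to show that the threshold for the local theory of bounded solutions is $m_s$. If $m>m_s$ and $0\le u\le1$ solves \eqref{pme} in $B_1\times(-1,0]$, then
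\begin{equation}\label{intro}
u(x,t)^{1-m}\le C\big(u(y,s)^{1-m}+|t-s|\big)
\end{equation}
for all $x,y\in B_{1/2}$ and $s,t\in(-\frac12,0]$, with $C=C(n,m)$. No boundary condition is imposed, and the times need not be ordered. The inequality contains the elliptic Harnack inequality and the sharp extinction rate. It comes with bounds for all derivatives, in particular $u^{1-m}$ is Lipschitz. For every $m\le m_s$, inequality \eqref{intro} fails.

In Section~\ref{s:ancient} we prove a Liouville theorem for ancient solutions. The Harnack inequality is derived from it in Section~\ref{s:harnack}; the precise statement is Theorem~\ref{t:main}. In Section~\ref{s:obstacle} we turn to the obstacle problem, for which H\"older continuity was shown in \cite{CS,MSa}. For $m>m_s$ and regular obstacles we prove that $\nabla^2u^m$ and $\partial_tu$ are locally bounded (Theorem~\ref{t:obstacle}). Appendix~\ref{s:sharp} contains the counterexample for $m\le m_s$. We do not determine the optimal H\"older exponent in that remaining range.

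Reducing a priori estimates to a Liouville theorem is a familiar strategy, see \cite{PQS}. Our Liouville theorem is a parabolic version of the theorem of Gidas and Spruck \cite{GS}. The corresponding result for the semilinear heat equation is due to Quittner \cite{Q} and rests on a weighted energy. We use instead the method of moving spheres of Li and Zhu \cite{LZ}. For $m=m_s$ the PME is invariant under the Kelvin transform, which was exploited in \cite{Ye,dPS}. For other exponents the transform produces an error that is a multiple of $\partial_tu$ and in general has no sign. However, arguments of B\'enilan and Crandall \cite{BC} and of Herrero and Pierre \cite{HP} show that ancient solutions are nonincreasing in time. The observation behind our proof is that the error then has the favorable sign exactly when $m>m_s$.

\section{Preliminaries}

Throughout, $0<m<1$ and
\[
q=\tfrac1m,\qquad \delta=q-1,\qquad w=u^m,\qquad\text{so that}\qquad u^{1-m}=w^\delta .
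\]
We allow a bounded source term and write the equation as
\begin{equation}\label{eqw}
\partial_tw^q-\Delta w=f.
\end{equation}
Unless a source is mentioned, $f=0$.

\begin{definition}
A nonnegative, locally bounded function $w$ with $\nabla w\in L^2_\loc$ is a weak solution to \eqref{eqw} if
\[
\iint\big(-w^q\partial_t\varphi+\nabla w\cdot\nabla\varphi\big)\d x\d t=\iint f\varphi\d x\d t
\]
for all smooth $\varphi$ with compact support in the interior of the domain. We also call $u=w^q$ a weak solution.
\end{definition}

For $m>m_s$, local boundedness is automatic in the usual energy class \cite[Appendix B]{DGV}. For the next result see \cite{DiB,Sa}. Its last assertion follows from the Caccioppoli inequality.

\begin{theorem}\label{t:cont}
Let $M,\Lambda>0$ and let $B$ be a ball. The weak solutions to \eqref{eqw} in $B\times(t_1,t_2]$ with $w\le M$ and $|f|\le\Lambda$ have continuous representatives, and these are equicontinuous on compact subsets of $B\times(t_1,t_2]$. If such solutions converge locally uniformly and their sources converge weakly$^*$, then the limit is a weak solution with the limiting source.
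\end{theorem}

We always use the continuous representative. The following is a consequence of the existence, comparison and stability results in \cite{Ab}; see \cite[Section 2]{MSch}.

\begin{theorem}\label{t:approx}
Let $u\in C(\overline Q)$ be a weak solution to \eqref{pme} in $Q=B\times(t_1,t_2]$. For $\eps>0$ there is a weak solution $u_\eps\in C(\overline Q)$ that equals $u+\eps$ on the parabolic boundary. It satisfies $\eps\le u_\eps\le\sup u+\eps$, and $u_\eps\to u$ locally uniformly in $Q$ as $\eps\to0$.
\end{theorem}

For $z=(x,t)$ and $r,\omega>0$ we write
\[
Q_r^\omega(z)=B_r(x)\times(t-\omega^\delta r^2,t],\qquad Q_r=Q_r^1(0,0).
\]
If $w$ solves \eqref{eqw} in $Q^\omega_r(z)$, then
\begin{equation}\label{scale}
v(y,s)=\omega^{-1}w(x+ry,\,t+\omega^\delta r^2s)
\end{equation}
solves \eqref{eqw} in $Q_1$, with the source multiplied by $r^2/\omega$.

\begin{definition}
A radius $r>0$ is \emph{admissible} for $w$ at $z$ if $w(z)>0$, the cylinder $Q_r^{w(z)}(z)$ lies in the domain of $w$, and
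\[
\tfrac12w(z)\le w\le2w(z)\quad\text{in }Q_r^{w(z)}(z).
\]
\end{definition}

Radii smaller than an admissible one are admissible, and the notion is compatible with \eqref{scale}. If $r$ is admissible and $\omega=w(z)$, the equation for $v$ is uniformly parabolic in $Q_1$. The classical theory \cite{LSU} therefore gives the next lemma.

\begin{lemma}\label{l:classical}
Let $r$ be admissible at $z$ for a weak solution $w$ to \eqref{eqw}, and define $v$ by \eqref{scale} with $\omega=w(z)$.
\begin{itemize}
\item[(i)] If $f=0$, then $v$ is smooth in $Q_1$, and for $a>0$ and $j,k\ge0$,
\[
|\partial_t^j\nabla^kw^a(z)|\le C(n,m,a,j,k)\,w(z)^{a-j\delta}r^{-k-2j}.
\]
\item[(ii)] If $r^2|f|\le Nw(z)$, then $v\in W^{2,1}_p(Q_{1/2})$ for all $p<\infty$. For some $\alpha\in(0,1)$, the norms of $v$ and $\nabla v$ in $C^{\alpha,\alpha/2}(Q_{1/2})$ are bounded in terms of $n,m,N$.
\end{itemize}
\end{lemma}

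\section{Ancient solutions}\label{s:ancient}

We begin with monotonicity in time, which needs no growth condition. The proof combines the scaling argument of \cite{BC} with the comparison argument of \cite{HP}.

\begin{lemma}\label{l:mono}
Let $v\ge0$. Suppose that $v$, $\nabla v$, $\nabla^2v$ and $\partial_tv^q$ are continuous in $\R^n\times(-\infty,0]$ and that $\partial_tv^q=\Delta v$. Then $v$ is nonincreasing in time.
\end{lemma}

\begin{proof}
Let $u=v^q$, $t_0<0$, $\kappa>1$ and $t_1=t_0+|t_0|/\kappa$. The function
\[
\tilde u(x,t)=\kappa^{-\frac1{1-m}}u\big(x,t_0+\kappa(t-t_0)\big)
\]
solves \eqref{pme} for $t_0\le t\le t_1$, and $\tilde u\le u$ at time $t_0$. Put $p=(\tilde u-u)_+$ and $P=(\tilde u^m-u^m)_+$. Then $P\le p^m$, and Kato's inequality gives $\partial_tp\le\Delta P$ in the sense of distributions.

Fix $x_0$ and let $\zeta(x)=(1-|x-x_0|^2/R^2)_+^{2/(1-m)}$, so that $|\Delta\zeta|\le CR^{-2}\zeta^m$. By H\"older's inequality, $I(t)=\int p\zeta\d x$ satisfies $I'\le CR^{n(1-m)-2}I^m$. Since $I(t_0)=0$, we obtain
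\[
R^{-n}\int_{B_{R/2}(x_0)}p(x,t)\d x\le C\big(|t_0|R^{-2}\big)^{\frac1{1-m}}\qquad\text{for }t_0\le t\le t_1 .
\]
The continuous function $Z=\int_{t_0}^{t_1}P\d t$ is subharmonic, because $\Delta Z\ge p(\cdot,t_1)\ge0$. The mean value inequality and Jensen's inequality yield
\[
Z(x_0)\le C|t_0|\big(|t_0|R^{-2}\big)^{\frac m{1-m}}.
\]
Letting $R\to\infty$, we find $Z=0$, that is, $\tilde u\le u$. Given $t<t'\le0$, take $t_0<t$ and $\kappa=\frac{t'-t_0}{t-t_0}$. Then $u(x,t')\le\kappa^{1/(1-m)}u(x,t)$, and $\kappa\to1$ as $t_0\to-\infty$.
\end{proof}

\begin{definition}
For $K>0$, let $\A_K$ be the class of smooth positive solutions to $\partial_tv^q=\Delta v$ in $\R^n\times(-\infty,0]$ such that
\begin{equation}\label{AK}
|\nabla v|\le Kv\qquad\text{and}\qquad|\partial_tv^\delta|\le K.
\end{equation}
\end{definition}

The class is invariant under translations in space and under the maps $v\mapsto\omega^{-1}v(x,t_0+\omega^\delta t)$ with $t_0\le0$ and $\omega>0$. By Lemma~\ref{l:mono}, every $v\in\A_K$ satisfies
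\begin{equation}\label{signs}
\partial_tv\le0\qquad\text{and}\qquad\Delta v\le0.
\end{equation}

\begin{lemma}\label{l:compact}
Let $L_k\to\infty$, and let $v_k$ be smooth positive solutions in $Q_{L_k}$ that satisfy \eqref{AK} and $v_k(0,0)=1$. Then a subsequence converges with all derivatives, locally uniformly in $\R^n\times(-\infty,0]$, to some $v\in\A_K$.
\end{lemma}

\begin{proof}
From \eqref{AK} we get
\begin{equation}\label{growth}
v_k(x,0)\ge e^{-K|x|},\qquad v_k(x,t)^\delta\le e^{\delta K|x|}+K|t|.
\end{equation}
Thus the functions $v_k^\delta$ are locally equi-Lipschitz, and along a subsequence $v_k\to v\ge0$ locally uniformly.

By \eqref{AK} there is $r=r(m,K)>0$ that is admissible for $v_k$ at every $z$ with $Q_r^{v_k(z)}(z)\subset Q_{L_k}$. By \eqref{growth}, this covers any given compact set once $k$ is large. Lemma~\ref{l:classical} shows that $\nabla^3v_k$ is locally uniformly bounded. By interpolation, $\nabla v_k$ and $\nabla^2v_k$ converge locally uniformly. Hence Lemma~\ref{l:mono} applies to $v$, and
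\[
v(x,t)\ge v(x,0)\ge e^{-K|x|}>0.
\]
Now Lemma~\ref{l:classical} bounds all derivatives of $v_k$ on compact sets, and the claim follows.
\end{proof}

For $n\ge3$ and $\lambda>0$ we use the Kelvin transform in the space variable,
\[
\K_\lambda v(y,t)=\Big(\frac\lambda{|y|}\Big)^{n-2}v\Big(\frac{\lambda^2y}{|y|^2},t\Big),
\]
and we write $B_\lambda^*=B_\lambda\setminus\{0\}$. The next lemma is the source of the restriction on $m$.

\begin{lemma}\label{l:kelvin}
Let $n\ge3$, $m_s<m<1$ and $v\in\A_K$. Suppose that $D=\K_\lambda v-v$ is nonnegative in $B_\lambda^*\times(-\infty,0]$. Then
\begin{equation}\label{super}
qv^\delta\partial_tD-\Delta D\ge0\qquad\text{and}\qquad D>0
\end{equation}
in this set, and the radial derivative satisfies $\partial_rD<0$ on $\partial B_\lambda\times(-\infty,0]$.
\end{lemma}

\begin{proof}
Let $V=\K_\lambda v$ and $\sigma=n+2-q(n-2)$. The condition $m>m_s$ means that $\sigma>0$. We have
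\[
\Delta V(y,t)=\Big(\frac\lambda{|y|}\Big)^{n+2}(\Delta v)\Big(\frac{\lambda^2y}{|y|^2},t\Big)=\Big(\frac\lambda{|y|}\Big)^{\sigma}\partial_tV^q(y,t).
\]
Since $qv^\delta\partial_tv=\Delta v$, it follows that
\begin{equation}\label{identity}
qv^\delta\partial_tD-\Delta D=q\,(-\partial_tV)\Big[\Big(\frac\lambda{|y|}\Big)^\sigma V^\delta-v^\delta\Big].
\end{equation}
The bracket is strictly positive in $B_\lambda^*$ because $V\ge v$, and $-\partial_tV\ge0$ by \eqref{signs}. This proves the first inequality in \eqref{super}.

Suppose that $D$ vanishes at a point of $B_\lambda^*\times\{t_0\}$. By the strong maximum principle \cite[Chapter 3]{PW}, $D=0$ in $B_\lambda^*\times(-\infty,t_0]$. There \eqref{identity} gives $\partial_tV=0$. This says that $\partial_tv=0$ outside $B_\lambda$, and since $V=v$, also inside. So $v(\cdot,t_0)$ is a positive harmonic function in $\R^n$ and hence constant. But then $V>v$ in $B_\lambda^*\times\{t_0\}$, a contradiction. Therefore $D>0$. As $D=0$ on $\partial B_\lambda$, the last claim is Hopf's lemma.
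\end{proof}

\begin{theorem}\label{t:liouville}
If $m_s<m<1$, then every $v\in\A_K$ is constant.
\end{theorem}

\begin{proof}
By the equation, it suffices to show that $\nabla v=0$. For $n=2$ this follows from \eqref{signs}, since positive superharmonic functions in the plane are constant. Let $n\ge3$ and
\[
S=\big\{\lambda>0:\ \K_\lambda v\ge v\text{ in }B_\lambda^*\times(-\infty,0]\text{ for \emph{every} }v\in\A_K\big\}.
\]
By the invariances of $\A_K$, we have $\lambda\in S$ as soon as the inequality holds at $t=0$ for all $v\in\A_K$ with $v(0,0)=1$. The set $S$ is closed in $(0,\infty)$. We show that it is nonempty and open.

\emph{Step 1: $S$ is nonempty.} Let $r_0=\frac{n-2}{2K}$ and $\lambda=r_0/e$. Take $v\in\A_K$ with $v(0,0)=1$ and omit the argument $t=0$. For $y\in B_\lambda^*$ put $y^*=\lambda^2y/|y|^2$. Then
\[
\K_\lambda v(y)=\Big(\frac{|y^*|}{|y|}\Big)^{\frac{n-2}2}v(y^*)=\Big(\frac{|y^*|}\lambda\Big)^{n-2}v(y^*).
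\]
By \eqref{AK}, the function $r\mapsto r^{(n-2)/2}v(ry/|y|)$ is nondecreasing on $(0,r_0]$. This gives $\K_\lambda v(y)\ge v(y)$ if $|y^*|\le r_0$. Let $|y^*|>r_0$. Since $v$ is positive and superharmonic, and $v\ge e^{-Kr_0}$ on $\partial B_{r_0}$, we have $v(y^*)\ge e^{-Kr_0}(r_0/|y^*|)^{n-2}$. Hence
\[
\K_\lambda v(y)\ge e^{n-2-Kr_0}=e^{Kr_0}\ge v(y).
\]
Thus $\lambda\in S$.

\emph{Step 2: $S$ is open.} Suppose that $\lambda\in S$ and $\lambda_k\to\lambda$ with $\lambda_k\notin S$. Then there are $v_k\in\A_K$ with $v_k(0,0)=1$ and points $y_k\in B^*_{\lambda_k}$ such that
\begin{equation}\label{violation}
\K_{\lambda_k}v_k(y_k,0)<v_k(y_k,0).
\end{equation}
By Lemma~\ref{l:compact} we may assume that $v_k\to v\in\A_K$ and $y_k\to y_\infty\in\overline B_\lambda$. Since $\lambda\in S$, Lemma~\ref{l:kelvin} applies to $D=\K_\lambda v-v$ and to each $D_k=\K_\lambda v_k-v_k$.

If $y_\infty\in B_\lambda^*$, then \eqref{violation} gives $D(y_\infty,0)\le0$, which is impossible. Suppose that $|y_\infty|=\lambda$. The function $\K_{\lambda_k}v_k-v_k$ vanishes on $\partial B_{\lambda_k}$. By \eqref{violation}, its radial derivative at time $0$ is positive somewhere between $y_k$ and $\lambda_ky_k/|y_k|$. Hence $\partial_rD(y_\infty,0)\ge0$, which is impossible as well. So $y_\infty=0$.

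By \eqref{growth}, $qv_k^\delta\le b:=q(e^{\delta K}+K)$ in $B_1\times[-1,0]$. Fix $0<\eps<\min\{1,\lambda\}$ with $b\eps^2\le n$. Since $D>0$, there is $A>0$ such that $D_k\ge A$ on $\partial B_\eps\times[-1,0]$ for all large $k$. The function
\[
\phi(y,t)=A(1+t)-\frac{Ab}{2n}(\eps^2-|y|^2)
\]
satisfies $qv_k^\delta\partial_t\phi-\Delta\phi\le0$. Moreover, $\phi\le D_k$ on $\partial B_\eps\times[-1,0]$ and on $B_\eps^*\times\{-1\}$. For $\eta>0$, the function $D_k+\eta|y|^{2-n}$ is a supersolution of the same linear equation, and it exceeds $\phi$ near the axis $y=0$. The maximum principle and the limit $\eta\to0$ give
\[
D_k(y,0)\ge\phi(y,0)\ge A/2\qquad\text{for }y\in B_\eps^* .
\]
With $\tilde y_k=(\lambda/\lambda_k)^2y_k\to0$, we conclude that
\[
\K_{\lambda_k}v_k(y_k,0)=\Big(\frac\lambda{\lambda_k}\Big)^{n-2}\K_\lambda v_k(\tilde y_k,0)\ge\Big(\frac\lambda{\lambda_k}\Big)^{n-2}\Big(v_k(\tilde y_k,0)+\frac A2\Big).
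\]
The right-hand side tends to $1+A/2$, whereas $v_k(y_k,0)\to1$. This contradicts \eqref{violation}.

\emph{Step 3: Conclusion.} We have shown that $S=(0,\infty)$. For $v\in\A_K$, the inequality $\partial_r(\K_\lambda v-v)\le0$ on $\partial B_\lambda$ reads $\partial_rv\ge-\frac{n-2}{2\lambda}v$. By translation invariance, $\xi\cdot\nabla v\ge-\frac{n-2}{2\lambda}v$ at every point and for every unit vector $\xi$. Letting $\lambda\to\infty$, we obtain $\nabla v=0$.
\end{proof}

\section{Harnack inequality}\label{s:harnack}

We first treat positive solutions. For $z=(x,t)\in Q_1$ let $d(z)=\min\{1-|x|,\sqrt{1+t}\}$.

\begin{lemma}\label{l:radius}
Let $m_s<m<1$. There is $\kappa=\kappa(n,m)>0$ with the following property. If $w\in C(\overline{Q_1})$ is a weak solution with $0<w\le1$ in $\overline{Q_1}$, then $\kappa d(z)$ is admissible for $w$ at every $z\in Q_1$.
\end{lemma}

\begin{proof}
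Since $w\le1$, we have $Q_r^{w(z)}(z)\subset Q_1$ whenever $r\le d(z)$. Let $\kappa(w)$ be the supremum of all $\kappa\in(0,1]$ for which the conclusion holds for $w$. It is positive, because $w$ is uniformly continuous and bounded away from zero.

Suppose that $\kappa_k=\kappa(w_k)\to0$ for some solutions $w_k$. Then $\frac12\kappa_kd(z)$ is admissible for $w_k$ at every $z$, while there is a point $z_k$ at which $2\kappa_kd(z_k)$ is not. Define $v_k$ by \eqref{scale} with $z=z_k$, $r=\kappa_kd(z_k)$ and $\omega=w_k(z_k)\le1$, and put $L_k=1/(2\kappa_k)$.

The points of $Q_{L_k}$ correspond to points $z$ with $d(z)\ge\frac12d(z_k)$. Hence the radius $\frac14$ is admissible for $v_k$ at every point of $Q_{L_k}$. By Lemma~\ref{l:classical}, $v_k$ satisfies \eqref{AK} there with $K=K(n,m)$. As $v_k(0,0)=1$, Lemma~\ref{l:compact} and Theorem~\ref{t:liouville} show that $v_k\to1$ locally uniformly along a subsequence. So the radius $2$ is admissible for $v_k$ at the origin for some $k$. This contradicts the choice of $z_k$.
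\end{proof}

We now come to the main result.

\begin{theorem}\label{t:main}
Let $m_s<m<1$, and let $u$ be a weak solution to \eqref{pme} in $B_\rho(x_o)\times(t_o-\tau,t_o]$ with $0\le u\le M$. Put
\[
R=\min\Big\{\rho,\ \sqrt{\tau M^{m-1}}\Big\},\qquad Q'=B_{\rho/2}(x_o)\times(t_o-\tfrac\tau2,t_o].
\]
There is $C=C(n,m)$ such that for all $(x,t),(y,s)\in Q'$,
\begin{equation}\label{harnack}
u(x,t)^{1-m}\le e^{C|x-y|/R}\Big(u(y,s)^{1-m}+C\,\frac{|t-s|}{R^2}\Big).
\end{equation}
Moreover, at every point of $Q'$ where $u>0$, and for all $j,k\ge0$,
\begin{equation}\label{derivatives}
|\partial_t^j\nabla^ku|\le C(n,m,j,k)\,R^{-k-2j}\,u^{1-j(1-m)}.
\end{equation}
\end{theorem}

\begin{remark}
If $|x-y|\le R$ and $|t-s|\le u(y,s)^{1-m}R^2$, then \eqref{harnack} gives $u(x,t)\le Cu(y,s)$, whatever the order of $s$ and $t$. The size of the solution enters only through $R$, and no lower bound is needed. The function $u^{1-m}$ is Lipschitz in $Q'$. If $u$ vanishes at a point of $Q'$ at time $s$, then $u\le C'|t-s|^{1/(1-m)}$ in all of $Q'$, with $C'=C'(n,m,\rho,R)$. The separable solutions $u=(s-t)_+^{1/(1-m)}U(x)$ show that this exponent is optimal.
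\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $z\in Q'$, $r=R/4$ and $\omega=(2M)^m$. The closure of $Q_r^\omega(z)$ lies in the domain of $u$. So the function $v$ in \eqref{scale} is continuous in $\overline{Q_1}$, and $v^q\le\frac12$. By Theorem~\ref{t:approx}, $v$ is the locally uniform limit of solutions $v_\eps$ to which Lemma~\ref{l:radius} applies. Thus $\kappa/2$ is admissible for $v_\eps$ at every point of $Q_{1/2}$, and Lemma~\ref{l:classical} gives
\[
|\nabla v_\eps^\delta|\le Cv_\eps^\delta,\qquad|\partial_tv_\eps^\delta|\le C\qquad\text{in }Q_{1/2}.
\]
We integrate these bounds, let $\eps\to0$ and scale back. For points of $Q_{r/2}^\omega(z)$ this yields
\[
u(x,t)^{1-m}\le e^{C|x-y|/R}u(y,t)^{1-m},\qquad\big|u(y,t)^{1-m}-u(y,s)^{1-m}\big|\le C\frac{|t-s|}{R^2}.
\]
The size of $Q_{r/2}^\omega(z)$ does not depend on $z$. By subdividing segments, both inequalities extend to all of $Q'$, and \eqref{harnack} follows.

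If $u(z)>0$, the admissibility of $\kappa/2$ at the origin passes from $v_\eps$ to $v$. So $\kappa R/8$ is admissible for $w$ at $z$, and Lemma~\ref{l:classical} with $a=q$ gives \eqref{derivatives}.
\end{proof}

In return, Theorem~\ref{t:main} improves the Liouville theorem, so that only a bound on the size remains as a hypothesis.

\begin{corollary}\label{c:liouville}
Let $m_s<m<1$. A weak solution to \eqref{pme} in $\R^n\times(-\infty,0]$ with $u^{1-m}\le A(1+|t|)$ for some $A>0$ is constant.
\end{corollary}

\begin{proof}
At a point $(x,t)$ we apply Theorem~\ref{t:main} with $\tau=1+|t|$, $M^{1-m}=2A\tau$ and $\rho=(2A)^{-1/2}$. Then $R=\rho$ does not depend on the point. Hence each time slice of $w$ is either zero or positive, and where $w>0$ we have \eqref{AK} and $|\nabla^2w|\le Kw$ for some $K$. In particular, $\nabla w$ and $\nabla^2w$ are continuous everywhere, and $w$ is nonincreasing in time by Lemma~\ref{l:mono}. If $w(\cdot,t_1)>0$, then $w$ is constant for $t\le t_1$ by Theorem~\ref{t:liouville}. By continuity, the set of such times $t_1$ is open and closed in $(-\infty,0]$, and the claim follows.
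\end{proof}

The growth condition allows the separable solutions $w=(1-t)^{1/\delta}W(x)$, where $W$ is bounded and $-\Delta W=\frac q\delta W^q$. So the corollary contains the theorem of \cite{GS} for bounded solutions. It is false for $m\le m_s$, where positive bounded solutions $W$ exist.

\section{Optimal regularity for the obstacle problem}\label{s:obstacle}

Let $\Omega\subset\R^n$ be a bounded $C^{2,\alpha}$-domain and $\Omega_T=\Omega\times(0,T)$. We consider obstacles $\psi\ge0$ such that
\begin{equation}\label{psi}
\psi\in C_0(\Omega_T),\qquad\nabla^2\psi^m\in L^\infty(\Omega_T),\qquad\partial_t\psi^m\in L^\infty(\Omega_T).
\end{equation}
Following \cite{MS}, a weak solution to the obstacle problem with zero boundary values is a function $u\in C([0,T];L^{m+1}(\Omega))$ with $u\ge\psi$, $u(\cdot,0)=0$ and $u^m\in L^2(0,T;H^1_0(\Omega))$ that satisfies
\begin{equation}\label{vi}
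\iint_{\Omega_T}\eta\Big[\zeta'\Big(\frac{u^{m+1}}{m+1}-ug^m\Big)-\zeta u\,\partial_tg^m\Big]+\zeta\,\nabla u^m\cdot\nabla\big(\eta(g^m-u^m)\big)\d x\d t\ge0.
\end{equation}
Here $\eta\in C_0^1(\Omega)$ and $\zeta\in W_0^{1,\infty}(0,T)$ are nonnegative. The comparison maps are all $g\ge\psi$ in $C([0,T];L^{m+1}(\Omega))$ with $g^m\in L^2(0,T;H^1(\Omega))$ and $\partial_tg^m\in L^{(m+1)/m}(\Omega_T)$.

By \cite[Theorem 5.2]{MS}, whose hypotheses follow from \eqref{psi}, every weak solution coincides with the minimal supersolution above $\psi$. In particular it is unique. Each of its time slices is either positive or identically zero \cite{MSch}. We first record that it solves an equation with a bounded source, using the penalization from \cite{BLS}.

\begin{lemma}\label{l:LS}
Assume \eqref{psi}. The weak solution $u$ to the obstacle problem is bounded and continuous. It solves \eqref{eqw} with a source $f$ that vanishes in $\{u>\psi\}$ and satisfies $0\le f\le\Lambda:=\|\partial_t\psi-\Delta\psi^m\|_\infty$.
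\end{lemma}

\begin{proof}
Let $\chi_\eps(s)=\min\{1,(1+s/\eps)_+\}$. Let $u_\eps$ solve
\[
\partial_tu_\eps-\Delta u_\eps^m=\Lambda\chi_\eps(\psi-u_\eps)
\]
with zero initial and boundary values. The right-hand side is bounded and Lipschitz in $u_\eps$, so $u_\eps$ exists by the standard $L^1$-theory \cite{V1}, and $0\le u_\eps\le\Lambda t$. Where $\psi\ge u_\eps$, the right-hand side equals $\Lambda\ge\partial_t\psi-\Delta\psi^m$. The $L^1$-comparison inequality therefore gives $u_\eps\ge\psi$.

By the energy estimate and Theorem~\ref{t:cont}, a subsequence converges locally uniformly to some $\tilde u\ge\psi$ with $\tilde u^m\in L^2(0,T;H_0^1(\Omega))$. The limit solves \eqref{eqw} with a source $0\le f\le\Lambda$ that vanishes in $\{\tilde u>\psi\}$. Since $\partial_t\tilde u\in L^2(0,T;H^{-1}(\Omega))$, the usual chain rule shows that $\tilde u\in C([0,T];L^{m+1}(\Omega))$ and that the left-hand side of \eqref{vi} for $\tilde u$ equals
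\[
\iint_{\Omega_T}f\zeta\eta\,(g^m-\tilde u^m)\d x\d t=\iint_{\Omega_T}f\zeta\eta\,(g^m-\psi^m)\d x\d t\ge0.
\]
So $\tilde u$ is a weak solution to the obstacle problem, and $\tilde u=u$ by uniqueness.
\end{proof}

The next lemma carries Theorem~\ref{t:main} over to equations with a source.

\begin{lemma}\label{l:source}
Let $m_s<m<1$, and let $w$ be a weak solution to \eqref{eqw} with bounded $f$ in an open set. For every compact subset $E$ there is $c>0$ such that $c\sqrt{w(z)}$ is admissible at every $z\in E$ with $w(z)>0$.
\end{lemma}

\begin{proof}
We claim that there are $\theta,\eta\in(0,\frac12)$, depending only on $n$ and $m$, such that for weak solutions in $Q_1$,
\begin{equation}\label{decay}
w\le1,\quad|f|\le\eta,\quad w(0,0)\le\eta\qquad\Longrightarrow\qquad w\le\theta^2\ \text{ in }B_\theta\times(-\theta^{2q},0].
\end{equation}
By Theorem~\ref{t:main}, a solution $w\le1$ in $Q_1$ with $f=0$ and $w(0,0)=0$ satisfies $w^\delta\le C|t|$ in $Q_{1/2}$. Since $2q/\delta>2$, we can fix $\theta$ with $(C\theta^{2q})^{1/\delta}\le\frac12\theta^2$. If \eqref{decay} failed for a sequence $\eta\to0$, Theorem~\ref{t:cont} would produce such a solution whose maximum on $\overline B_\theta\times[-\theta^{2q},0]$ is at least $\theta^2$. This contradiction proves the claim.

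We rescale by \eqref{scale} around $z\in E$, with $\omega$ large and then $r$ small, both independent of $z$. So we may assume that $z=(0,0)$ and that $w\le1$ and $|f|\le\eta$ in $Q_1$. The functions
\[
w_j(y,s)=\theta^{-2j}w(\theta^jy,\theta^{2qj}s),\qquad j\ge0,
\]
also have sources bounded by $\eta$. Let $j$ be the first index with $w_j(0,0)>\eta$. By \eqref{decay} and induction, $w_j\le1$ in $Q_1$. By Theorem~\ref{t:cont}, a radius $c_0=c_0(n,m)$ is admissible for $w_j$ at the origin. Hence $c_0\theta^j$ is admissible for $w$, and $\theta^j\ge\sqrt{w(0,0)}$ because $w_j(0,0)\le1$.
\end{proof}

We also need the classical estimate for uniformly parabolic obstacle problems, cf.\ \cite{PS}. We include a proof, since our coefficient is only H\"older continuous.

\begin{lemma}\label{l:linear}
Let $b\ge1/N$ and $\|b\|_{C^{\alpha,\alpha/2}(Q_1)}\le N$. Suppose that $v\in W^{2,1}_p(Q_1)$ for all $p<\infty$, that $v\ge\Psi$, and that $b\,\partial_tv=\Delta v$ in $\{v>\Psi\}$. If
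\[
|v|+|\nabla v|+|b\,\partial_tv-\Delta v|+|\nabla^2\Psi|+|\partial_t\Psi|\le N\quad\text{in }Q_1,
\]
then $|\nabla^2v|\le C(n,\alpha,N)$ almost everywhere in $Q_{1/2}$.
\end{lemma}

\begin{proof}
Let $z_0=(x_0,t_0)\in Q_{5/8}$ be a contact point. Put
\[
g=v-\Psi(z_0)-\nabla\Psi(z_0)\cdot(x-x_0),\qquad C_r=Q_1\cap\big(B_r(x_0)\times(t_0-r^2,t_0+r^2)\big),
\]
and $G(r)=\sup_{C_r}|g|$ for $r\le\frac14$. Then $g(z_0)=0$ and $g\ge-Cr^2$ in $C_r$. Also $G(\frac14)\le C$, because $\nabla\Psi(z_0)=\nabla v(z_0)$.

Let $h$ solve $b\,\partial_th=\Delta h$ in $C_r$ with $h=g$ on the parabolic boundary. The maximum principle gives $|g-h|\le Cr^2$ and $|h|\le G(r)$. Let $P$ be the Taylor polynomial of $h$ at $z_0$ of parabolic degree two. By Schauder's estimates, for $0<\vartheta\le\frac12$,
\[
|g-P|\le E:=Cr^2+C\vartheta^{2+\alpha}G(r)\qquad\text{in }C_{\vartheta r}.
\]
After enlarging $C$, we have $|P(z_0)|\le E$ and $P\ge-E$ in $C_{\vartheta r}$. In parabolic coordinates centered at $z_0$ with unit length $\vartheta r$, write
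\[
P=a+\xi\cdot x+x\cdot Ax+\beta t,\qquad\text{where } b(z_0)\beta=2\operatorname{tr}A.
\]
Evaluating at $(\pm x,0)$ gives $A\ge-2EI$, and evaluating at $(0,-1)$ gives $\beta\le2E$. Hence $|A|+|\beta|\le CE$, and then $|\xi|\le CE$. It follows that
\[
G(\vartheta r)\le Cr^2+C\vartheta^{2+\alpha}G(r),
\]
with $C$ independent of $\vartheta$. We choose $\vartheta$ with $C\vartheta^\alpha\le\frac12$ and iterate, which yields $G(r)\le Cr^2$.

Now let $z\in Q_{1/2}$ with $v(z)>\Psi(z)$. Let $r\le\frac1{16}$ be maximal such that $Q_r^1(z)$ contains no contact point. If $r=\frac1{16}$, Schauder's estimates bound $\nabla^2v(z)$. Otherwise the closure of $Q_r^1(z)$ contains a contact point $z_0$, and $Q^1_r(z)\subset C_{2r}$. Schauder's estimates for $g$ then give $|\nabla^2v(z)|\le Cr^{-2}G(2r)\le C$. Finally, $\nabla^2v=\nabla^2\Psi$ almost everywhere in the contact set.
\end{proof}

\begin{theorem}\label{t:obstacle}
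Let $m_s<m<1$ and assume \eqref{psi}. Then the weak solution $u$ to the obstacle problem, equivalently the minimal supersolution above $\psi$, satisfies
\[
\nabla^2u^m\in L^\infty_\loc(\Omega_T)\qquad\text{and}\qquad\partial_tu\in L^\infty_\loc(\Omega_T).
\]
\end{theorem}

\begin{proof}
Let $E\subset\Omega_T$ be compact and let $z\in E$ with $\omega=w(z)>0$. By Lemmas~\ref{l:LS} and \ref{l:source}, the radius $2r$ is admissible at $z$, where $r=c\sqrt\omega$ and $c>0$ does not depend on $z$. Let $v$ and $\Psi$ be obtained from $w$ and $\psi^m$ by \eqref{scale}. Since $r^2/\omega=c^2$, the source of $v$ is bounded by $c^2\Lambda$, and
\[
|\nabla^2\Psi|\le c^2\|\nabla^2\psi^m\|_\infty,\qquad|\partial_s\Psi|\le c^2\omega^\delta\|\partial_t\psi^m\|_\infty.
\]
By Lemma~\ref{l:classical}\,(ii), the hypotheses of Lemma~\ref{l:linear} hold with $b=qv^\delta$ and with $N$ independent of $z$. Scaling back, we obtain $|\nabla^2w|\le C\omega/r^2=C/c^2$ almost everywhere in $Q^\omega_{r/2}(z)$.

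The interiors of these cylinders cover the part of $\{u>0\}$ in the interior of $E$. Each time slice of $u$ is positive or identically zero, so $\nabla^2w$ is bounded in the whole interior of $E$. The bound for $\partial_tu=\Delta w+f$ follows.
\end{proof}

This regularity is optimal, since $\partial_tu-\Delta u^m$ in general jumps across the boundary of the contact set. We do not claim that the range of $m$ in Theorem~\ref{t:obstacle} is the largest possible.

\appendix
\section{On the range $m\le m_s$}\label{s:sharp}

We show that Theorem~\ref{t:main} fails for every $m\le m_s$, even if the constant may depend on the solution. Concentration at the extinction time is a known phenomenon in this range, see \cite{GK,V2}. The short argument below follows the energy method of \cite{BH}.

\begin{proposition}
Let $n\ge3$ and $0<m\le m_s$. Let $u$ solve \eqref{pme} in $B_1\times(0,\infty)$ with $u^m(x,0)=1-|x|^2$ and zero lateral boundary values. Then $0\le u\le1$, the extinction time $T$ is finite, and for $0<|x|<1$,
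\[
\limsup_{t\uparrow T}\frac{u(0,t)^{1-m}}{T-t}=\infty,\qquad\limsup_{t\uparrow T}\frac{u(0,t)}{u(x,t)}=\infty.
\]
\end{proposition}

\begin{proof}
The function $w=u^m$ is radial and nonincreasing in $|x|$. We compare it with functions $(T'-t)_+^{1/\delta}\Phi(x)$. These are supersolutions if $-\Delta\Phi\ge\frac q\delta\Phi^q$, and subsolutions if the reverse inequality holds.

For small $\eps>0$, the choice $\Phi=\eps(2-|x|^2)$ gives a supersolution. Thus $w(0,t)\le\eps(T'-t)^{1/\delta}$ for some $t<T'$ implies $T\le T'$. Hence $T<\infty$ and
\begin{equation}\label{lower}
w(0,t)\ge\eps(T-t)^{1/\delta}\qquad\text{for }t<T.
\end{equation}
Next let $0<\rho<1$ and $\Phi=A(\rho^2-|x|^2)_+^3$. Then $\Delta\Phi\ge0$ except where $\rho^2-|x|^2>4\rho^2/(n+4)$. Since $q>1$, this choice gives a subsolution if $A=A(\rho)$ is large. Thus $w(\cdot,t)\ge A\rho^6(T'-t)^{1/\delta}$ in $B_\rho$ implies $T\ge T'$. Consequently, $w(x,t)\le A\rho^6(T-t)^{1/\delta}$ for $|x|=\rho$. So the second assertion follows from the first.

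Suppose that the first assertion fails. Then $W(x,s)=(T-t)^{-1/\delta}w(x,t)$, with $s=-\log(T-t)$, is bounded. It solves
\[
\partial_sW^q=\Delta W+\tfrac q\delta W^q
\]
with zero boundary values. By the standard energy inequality (cf.\ \cite{BH}),
\[
\int_{B_1}\Big(\tfrac12|\nabla W|^2-\tfrac q{\delta(q+1)}W^{q+1}\Big)(x,s)\d x+\tfrac{4q}{(q+1)^2}\int_{-\log T}^s\int_{B_1}\big|\partial_sW^{\frac{q+1}2}\big|^2\d x\d s'
\]
is bounded above. Since $W$ is bounded, $W(\cdot,s)$ is bounded in $H_0^1(B_1)$, and the double integral converges as $s\to\infty$. By Theorem~\ref{t:cont}, a subsequence of $W(\cdot,k+\cdot)$ converges locally uniformly to a time-independent function $W_\infty\in H_0^1(B_1)\cap L^\infty(B_1)$ with
\[
-\Delta W_\infty=\tfrac q\delta W_\infty^q,\qquad W_\infty\ge0.
\]
By \eqref{lower}, $W_\infty(0)\ge\eps$. But $q\ge\frac{n+2}{n-2}$, and Pohozaev's theorem \cite{Po} excludes such a solution in a ball.
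\end{proof}

\end{document}
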